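\documentclass[12pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\pE}{p_{\mathsf E}}
\newcommand{\pcov}{p_{\mathsf{cov}}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\emb}{emb}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\Inf}{Inf}

\begin{document}

\title{Thresholds of bounded-degree subgraphs by signed planting}
\author{Claude}
\date{Autonomous unpublished manuscript}

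\begin{abstract}
The threshold for $G(n,p)$ to contain a graph $H=H_n$ is within a logarithmic factor of the Kahn--Kalai expectation threshold of $H$. That factor may be needed in full, in part, or not at all. We explain where it comes from when $H$ has bounded degree.

If $H$ has at most $(1-\eps)n$ vertices, we show that its threshold always has the order of its expectation threshold. For larger $H$, including spanning graphs, we introduce a ``covering threshold,'' an explicit first moment quantity that measures the coupon collector obstruction. We prove that the threshold of every bounded-degree $H$ is at most a constant times the larger of its expectation and covering thresholds. This is tight whenever $H$ has at most exponentially many connected subgraphs of each size, up to isomorphism. In particular it gives the order of the threshold of every bounded-degree graph that is planar, excludes a fixed minor, or is vertex-transitive.

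The proof plants $H$ together with a \emph{signed} mixture of other graphs, chosen to cancel the fluctuations of the likelihood ratio. This needs spare vertices, which we then remove by comparing pivotal probabilities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the appearance of a prescribed graph $H=H_n$ in the Erd\H{o}s--R\'enyi random graph $G(n,p)$. The graph $H$ may have any number of vertices up to $n$, but its degrees are bounded by a constant $\Delta$. Its \emph{threshold} $p_c(H)$ is the value of $p$ at which $G(n,p)$ contains a copy of $H$ with probability $1/2$. Our subject is the order of magnitude of $p_c(H)$.

The basic lower bound is the \emph{expectation threshold} $\pE(H)$, the least $p$ at which every subgraph of $H$ has at least one copy in expectation. Kahn and Kalai \cite{KK07} conjectured that it is correct up to a factor $O(\log n)$. For bounded degrees this follows from \cite{FKNP21}. After progress in \cite{DKP25,Tra26}, a proof for all graphs was recently given in \cite{Ope26}.

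Within the logarithmic window, the answer depends on $H$. The ratio $p_c/\pE$ has order $\log n$ for a perfect matching, order $(\log n)^{1/3}$ for a triangle factor \cite{JKV08}, and order one for the square of a Hamilton cycle \cite{KNP21}. This leaves the question:
\begin{quotation}
\centering\emph{For which $H$ is the threshold of larger order than\\ the expectation threshold, and by how much?}
\end{quotation}
Mossel, Niles-Weed, Sohn, Sun and Zadik \cite{MNSSZ23} related expectation thresholds to the \emph{planted} model, in which a random copy of $H$ is added to $G(n,p)$. They found that the logarithm is absent there. For instance, a planted perfect matching is unrecoverable as soon as $p\gg1/n$. As they point out, the logarithm for matchings in the null model is due to coupon collecting: every vertex needs an edge. This suggests a second question:
\begin{quotation}
\centering\emph{Can the planted model be used to show that\\ coupon collecting is the only source of the logarithm?}
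\end{quotation}

\subsection{An overview}

A few vertices of $G(n,p)$ have unusually poor neighborhoods. If $H$ is nearly spanning, some of them must be used, so $H$ must have enough vertices whose surroundings are easy to find. The \emph{covering threshold} $\pcov(H)$ (Definition~\ref{d:cov}) makes this requirement quantitative. Like $\pE(H)$, it is defined in terms of expected subgraph counts only.

\begin{theorem}[informal version of the main results]\label{t:informal}
Let $H$ have bounded degree.
\begin{enumerate}[(a)]
\item If $H$ has at most $(1-\eps)n$ vertices, then $p_c(H)\asymp\pE(H)$.
\item In all cases, $p_c(H)\lesssim\max\{\pE(H),\pcov(H)\}$.
\item If $H$ has $e^{O(m)}$ non-isomorphic connected subgraphs with $m$ edges, for each $m$, then
\[p_c(H)\asymp\max\{\pE(H),\pcov(H)\}\,.\]
\end{enumerate}
\end{theorem}

The formal statements are Corollary~\ref{c:nolog}, Theorem~\ref{t:upper} and Theorem~\ref{t:main}, respectively. The hypothesis of (c) holds for planar graphs, graphs excluding a fixed minor, vertex-transitive graphs, factors, and graphs of logarithmic girth. It is used only in the lower bound.

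\subsection{Further motivations}

Our results bear on two lines of research.
\begin{enumerate}[1.]
\item \textbf{Removing the logarithm.}
Riordan's second moment theorem \cite{Rio00} gives thresholds without logarithms for many spanning graphs. So do refinements of the fragmentation method \cite{KNP21,EP23,Spi23,Zhu25}. Roughly speaking, these results need the small subgraphs of $H$ to be far more abundant in $G(n,p)$ than in $H$. Other cases have needed arguments of their own, such as that of Alon, Krivelevich and Sudakov \cite{AKS07} for almost spanning trees.

Kahn, Kam\v{c}ev and Dubroff asked whether only nearly spanning graphs can have a threshold of larger order than the (fractional) expectation threshold; see \cite{Dub26}. Dubroff \cite{Dub26} showed that the answer is no, using graphs of growing maximum degree, and called for a proper formalization of the coupon collector intuition. For bounded degrees, part (a) shows that the answer is yes, and parts (b) and (c) provide such a formalization.

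\item \textbf{Fractional powers of the logarithm.}
The general theorems of \cite{FKNP21,PP24} give a full factor of $\log n$. Fractional powers were obtained for factors of strictly balanced graphs by Johansson, Kahn and Vu \cite{JKV08}, who also conjectured a formula for all factors. Riordan \cite{Rio22} gave another approach, by coupling with random hypergraphs. Both arguments use the fact that $H$ is a disjoint union of copies of one small graph. Our formula needs no such structure.
\end{enumerate}

On the technical side, the main new idea is to use a planted model whose prior is a signed measure. Its analysis uses the standard Fourier expansion of the likelihood ratio, and the classical induction for polymer partition functions \cite{GK71,SS05}. Fourier methods were recently brought to the study of spread measures by Li \cite{Li26}.

The second half of the proof follows the scheme of Aizenman and Grimmett \cite{AG91} for trading one percolation parameter against another. It was also suggested by the coupling of Ferber and Krivelevich \cite{FK16}, in which unused colors play the role of our unused vertices. Its local step is a version of the minimal fragment argument of \cite{ALWZ21,FKNP21,PP24}. The proofs below do not rely on any earlier threshold theorem.

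\section{Main results}

This section has four parts.
\begin{itemize}
\item In \S\ref{ss:defs} we define the two thresholds that enter our formula.
\item In \S\ref{ss:main} we state the formula, Theorem~\ref{t:main}, and work out examples.
\item In \S\ref{ss:beyond} we state the results that hold for all bounded-degree graphs.
\item In \S\ref{ss:outline} we explain the proof.
\end{itemize}

\subsection{Expectation and covering thresholds}\label{ss:defs}

Throughout, $\Delta\ge2$ and $H$ is a graph with at least one edge and maximum degree at most $\Delta$. We add isolated vertices so that \emph{$H$ has exactly $n$ vertices}. Copies and subgraphs need not be induced. We write $v(K)$ for the number of vertices of a graph $K$ and $|K|$ for its number of edges. A \emph{piece} is a connected graph with at least one edge, and a \emph{piece of $H$} is a subgraph of $H$ that is a piece.

Let $M_J$ be the number of copies of $J$ in the complete graph $K_n$. As in \cite{MNSSZ23}, we set
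\[
\pE(H)=\max_J\,(M_J)^{-1/|J|}\,,
\]
where $J$ ranges over nonempty subgraphs of $H$ without isolated vertices. Markov's inequality gives $p_c(H)\ge\pE(H)/2$.

For a connected graph $K$, put
\[
\mu_K(p)=n^{v(K)-1}p^{|K|}\,.
\]
This is roughly the expected number of copies of $K$ at a given vertex of $G(n,p)$. For $x\in V(H)$, let
\[
\lambda_x(p)=\min\big\{\mu_K(p):K\text{ is a piece of $H$ containing }x\big\}\,,
\]
with $\lambda_x(p)=\infty$ if $x$ is isolated. Heuristically, a vertex of $G(n,p)$ is unable to play the role of $x$ with probability about $e^{-\lambda_x(p)}$. The $j$ poorest vertices of $G(n,p)$ can therefore only play roles with $\lambda_x(p)\gtrsim\log(n/j)$.

\begin{definition}[covering threshold]\label{d:cov}
For $0<\eps\le1/2$, let $\pcov^\eps(H)$ be the infimum of all $p>0$ such that
\begin{equation}\label{e:cov}
\#\Big\{x\in V(H):\lambda_x(p)\ge\log\frac nj\Big\}\ge j
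\qquad\text{for all integers }1\le j\le\eps n\,.
\end{equation}
The \emph{covering threshold} of $H$ is $\pcov(H)=\pcov^{1/2}(H)$.
\end{definition}

Condition \eqref{e:cov} always holds at $p=1$. By continuity and monotonicity, it holds for every positive $p\ge\pcov^\eps(H)$.

\subsection{Statement of the threshold characterization for tame graphs}\label{ss:main}

\begin{definition}[tame]
For $A\ge1$, the graph $H$ is \emph{$A$-tame} if, for every $m$, its pieces with $m$ edges fall into at most $A^m$ isomorphism classes.
\end{definition}

\begin{theorem}[characterization of the threshold]\label{t:main}
There is a constant $C=C(\Delta)$ such that every $A$-tame graph $H$ of maximum degree at most $\Delta$ satisfies
\[
\frac1{CA}\max\{\pE(H),\pcov(H)\}\le p_c(H)\le C\max\{\pE(H),\pcov(H)\}\,.
\]
\end{theorem}

The following bounded-degree graphs are tame, with $A$ independent of $n$. The justifications use the elementary counts (C1) and (C2) of \S\ref{ss:count}.
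\begin{itemize}
\item Subgraphs of a bounded-degree graph with boundedly many vertex orbits, by (C1). This includes vertex-transitive graphs, factors, grids, and powers of cycles.
\item Members of a fixed proper minor-closed class. Such a class has at most $v!\,e^{O(v)}$ labelled graphs on $v$ vertices \cite{NSTW06}, and by (C2) a piece has $e^{O(v)}$ automorphisms.
\item Graphs of girth at least $\delta\log n$, for fixed $\delta>0$. Pieces with $m<\delta\log n$ edges are trees. For larger $m$ there are at most $n\Delta^{2m}=e^{O(m)}$ pieces in all.
\end{itemize}
In the examples, $n$ is large and implicit constants may depend on $\Delta$. We use the bound
\begin{equation}\label{e:pE.upper}
\pE(H)\lesssim\max_K n^{-(v(K)-1)/|K|}
\end{equation}
from Lemma~\ref{l:first}(b), where $K$ ranges over the pieces of $H$.

\begin{example}[vertex-transitive graphs]
If $H$ is vertex-transitive then $\lambda_x$ does not depend on $x$, so the binding case of \eqref{e:cov} is $j=1$. With \eqref{e:pE.upper}, this gives
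\[
p_c(H)\asymp\max_K\bigg(\frac{\log n}{n^{v(K)-1}}\bigg)^{1/|K|}\,.
\]
This one formula covers perfect matchings, Hamilton cycles, clique factors \cite{JKV08} and the square of a Hamilton cycle \cite{KNP21}. By Theorem~\ref{t:upper}, its right-hand side is an upper bound, up to a constant, for every bounded-degree $H$.
\end{example}

\begin{example}[forests]
Let $H$ be a forest with exactly $m\le n/4$ isolated vertices. When $np\ge1$, every other vertex has $\lambda_x(p)=np$. Hence
\[
p_c(H)\asymp\frac1n\log\frac n{m+1}\,.
\]
For individual trees, the two ends of this range follow from \cite{AKS07} and \cite{Mon19}.
\end{example}

\begin{example}[cubic planar graphs]
Let $H$ be any $3$-connected cubic planar graph on $n$ vertices. Let $s(x)$ be the least number of edges spanned by a set $S\ni x$ that has at least two vertices and exactly three outgoing edges. List these numbers as $s_1\ge\dots\ge s_n$. We claim that
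\[
p_c(H)\asymp n^{-2/3}\max_{1\le j\le n/2}\Big(\log\frac nj\Big)^{1/s_j}\,.
\]
Take $p=\gamma n^{-2/3}$ with $\gamma\ge2$. A piece induced by a set with three outgoing edges has $\mu_K(p)=\gamma^{|K|}$. Every other non-spanning piece has $\mu_K(p)\ge n^{1/3}$, and a spanning piece has $\mu_K(p)\ge2^{n-1}/n$. So \eqref{e:cov} says that $\gamma^{s_j}\ge\log(n/j)$ for all $j\le n/2$. Also $\pE(H)\asymp n^{-2/3}$, by \eqref{e:pE.upper} and $M_H\le n^n$. This proves the claim.

For instance, suppose that every $3$-edge-cut surrounds a vertex or a triangle, and that about $n/\log n$ vertices lie in no triangle. Then the threshold has order $n^{-2/3}(\log\log n)^{1/3}$.
\end{example}

\subsection{Results beyond tame graphs}\label{ss:beyond}

The upper bound needs no assumption other than bounded degree. Moreover, \eqref{e:cov} need only be checked for $j\le\eps n$.

\begin{theorem}[upper bound for all bounded-degree graphs]\label{t:upper}
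For every $\Delta$ and $0<\eps\le1/2$ there is a constant $C=C(\Delta,\eps)$ such that every $H$ of maximum degree at most $\Delta$ satisfies
\[
p_c(H)\le C\max\{\pE(H),\pcov^\eps(H)\}\,.
\]
\end{theorem}

If $H$ has at least $\eps n$ isolated vertices then $\pcov^\eps(H)=0$. This gives:

\begin{corollary}[no logarithm for non-spanning graphs]\label{c:nolog}
If $H$ has maximum degree at most $\Delta$ and at most $(1-\eps)n$ non-isolated vertices, then
\[
\tfrac12\pE(H)\le p_c(H)\le C(\Delta,\eps)\,\pE(H)\,.
\]
\end{corollary}

The constant must depend on $\eps$, by the example of forests. It must also depend on $\Delta$, by the examples of \cite{Dub26}.

\subsection{Intuition from the planted model and proof outline}\label{ss:outline}

The likelihood ratio of the planted model to the null model is the number of copies of $H$ divided by its mean (see \cite[\S3.4]{MNSSZ23}). It vanishes on graphs that do not contain $H$, so it would be enough to show that it is close to one. This fails badly. For a matching with $N\asymp n$ edges and $p\asymp1/n$, its second moment is exponential in $n$.

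The Fourier coefficients of the likelihood ratio are determined by the subgraph counts of $H$. We record these counts in a polynomial $F$, with one variable for each type of piece. For the matching, $F(z)=(1+z)^N$. Planting $t$ further edges on spare vertices multiplies $F$ by $(1+z)^t$. A \emph{signed} mixture over $t$ multiplies $F$ by any polynomial $Q$ we like, as long as there are enough spare vertices for its degree. The resulting signed likelihood ratio still vanishes on graphs without $H$. We take $Q$ to be a truncation of the power series $1/F$. Then $FQ$ is close to one, and so is the signed likelihood ratio. This works for every bounded-degree $H$ (Theorem~\ref{t:signed}), because $F$ has no zeros in a polydisc whose radii do not depend on $n$.

To obtain spare vertices we enlarge the host by pools $U_0,U_1,\dots,U_k$ of geometrically decreasing sizes, where $k\asymp\log n$. For $i\ge1$ we insist that $U_i$ receive a set of vertices $x$ of $H$ with $\lambda_x(p)\ge i$. We then delete the pools in order. While $U_i$ is being deleted, the later pools guarantee that about $|U_{i+1}|$ genuine vertices are unused. A pivotal vertex of $U_i$ can be exchanged for any of them. As a result, deleting $U_i$ costs only a factor $\exp(O(1/h_i))$ in the density, where $h_i$ is essentially the least value of $\lambda_x$ among the vertices eligible for $U_i$. The covering condition ensures that $\sum_i1/h_i$ is bounded.

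\section{Signed planting and exchange: definitions and key estimates}

This section develops the general tools.
\begin{itemize}
\item In \S\ref{ss:count} we collect counting facts.
\item In \S\ref{ss:inverse} we construct an approximate inverse of the subgraph polynomial.
\item In \S\ref{ss:signed} we use it to embed $H$ when spare vertices are available.
\item In \S\ref{ss:exchange} we prove an inequality for pivotal probabilities.
\end{itemize}

\subsection{Counting pieces}\label{ss:count}

Write $\emb(K,H)$ for the number of injective homomorphisms from $K$ to $H$, and $\aut(K)=\emb(K,K)$. Every piece has $v(K)\le|K|+1\le2^{|K|}$. We use three simple bounds.
\begin{enumerate}
\item[(C1)] A vertex of $H$ lies in at most $\Delta^{2m}$ pieces with $m$ edges, since each such piece is traced by a closed walk of length $2m$.
\item[(C2)] At most $\Delta^{|K|}$ embeddings of a connected graph $K$ into a graph of maximum degree $\Delta$ send a given vertex to a given vertex. Hence $\aut(K)\le(2\Delta)^{|K|}$ for every piece $K$ of $H$.
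\item[(C3)] There are at most $2^{m^2}$ pieces with $m$ edges, up to isomorphism.
\end{enumerate}
Part (a) of the next lemma is known; the argument is from \cite{DKP25,Tra26}.

\begin{lemma}\label{l:first}
\textup{(a)} If $p\ge12\Delta\pE(H)$, then every piece $K$ of $H$ satisfies
\begin{equation}\label{e:emb}
1\le\emb(K,H)\le n^{v(K)}p^{|K|}\,.
\end{equation}
\textup{(b)} If $\mu_K(p)\ge1$ for every piece $K$ of $H$, then $\pE(H)\le2e^2\Delta p$.
\end{lemma}

\begin{proof}
(a) Take a maximal family of vertex-disjoint copies of $K$ in $H$, and let $b$ be its size. Its union is a subgraph of $H$, so $(n^{v(K)}\pE(H)^{|K|})^b/b!\ge1$. Thus $b\le e\,n^{v(K)}\pE(H)^{|K|}$. Every copy of $K$ meets the union, so (C2) gives $\emb(K,H)\le b\,v(K)^2\Delta^{|K|}$. Finally, $e\,v(K)^2\le12^{|K|}$.

(b) Let $J\subseteq H$ be the disjoint union of pieces $K_1,\dots,K_t$. Then $\aut(J)\le n^t(2\Delta)^{|J|}$ and $v(J)\le2|J|$. Since $M_J\ge(n/e)^{v(J)}/\aut(J)$, we get $M_J(2e^2\Delta p)^{|J|}\ge\prod_s\mu_{K_s}(p)\ge1$.
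\end{proof}

\subsection{An approximate inverse of the subgraph polynomial}\label{ss:inverse}

Let $w=(w_K)$ be a family of elements of a commutative Banach algebra with $\|1\|=1$, indexed by the pieces of $H$. Define
\[
\Xi(w)=\sum_{\mathcal F}\prod_{K\in\mathcal F}w_K\,,
\]
where $\mathcal F$ ranges over all sets of pairwise vertex-disjoint pieces of $H$, including the empty set.

\begin{lemma}\label{l:polymer}
Suppose $\|w_K\|,\|w'_K\|\le(8\Delta^2)^{-|K|}$ for all $K$. Then $\Xi(w)$ and $\Xi(w')$ are invertible, and
\[
\bigg\|\frac{\Xi(w)}{\Xi(w')}\bigg\|\le\exp\bigg(\sum_K4^{|K|}\|w_K-w'_K\|\bigg)\,.
\]
\end{lemma}

\begin{proof}
For $S\subseteq V(H)$, let $\Xi_S$ be the sum defining $\Xi(w)$, restricted to pieces inside $S$. We show by induction on $|S|$ that $\Xi_S$ is invertible and that $\|\Xi_{S-x}/\Xi_S\|\le2$ for all $x\in S$. We have $\Xi_\varnothing=1$ and
\[
\frac{\Xi_S}{\Xi_{S-x}}=1+\sum_{K:\,x\in V(K)\subseteq S}w_K\frac{\Xi_{S\setminus V(K)}}{\Xi_{S-x}}\,.
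\]
The last ratio is a product of $v(K)-1\le|K|$ ratios covered by the induction hypothesis. By (C1), the sum has norm at most $\sum_{m\ge1}\Delta^{2m}(8\Delta^2)^{-m}2^m=1/3$. So the left-hand side has an inverse of norm at most $2$, which completes the induction. The same argument applies to $w'$.

If $w$ and $w'$ differ only at $K$, then
\[
\frac{\Xi(w)}{\Xi(w')}=1+(w_K-w_K')\frac{\Xi_{V(H)\setminus V(K)}(w')}{\Xi(w')}\,.
\]
This has norm at most $1+2^{v(K)}\|w_K-w'_K\|$, and $2^{v(K)}\le4^{|K|}$. The general case follows by changing one coordinate at a time.
\end{proof}

We will need to distinguish different kinds of vertices and edges of $H$.

\begin{definition}[marking]\label{d:marking}
A \emph{marking} of $H$ consists of:
\begin{itemize}
\item a partition of $V(H)$ into \emph{classes} $X_0,\dots,X_k$;
\item distinct positive integers $n_0,\dots,n_k$ with $|X_i|\le n_i$;
\item a coloring of the edges in which all edges inside $X_0$ have the same color.
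\end{itemize}
A \emph{shape} is a piece of $H$, up to isomorphisms that preserve classes and colors. For a shape $\sigma$, let $|\sigma|$ be its number of edges, $v_i(\sigma)$ its number of vertices of class $i$, and $N_\sigma\ge1$ the number of pieces of $H$ with that shape. We call $\sigma$ \emph{ordinary} if all its vertices have class $0$.
\end{definition}

Fix a marking, and introduce a variable $z_\sigma$ for each shape. For a vector $a=(a_\sigma)$ of nonnegative integers, let $z^a=\prod_\sigma z_\sigma^{a_\sigma}$. Let $J_a$ be the disjoint union of $a_\sigma$ copies of each $\sigma$, and let $v_i(a)$ be its number of vertices of class $i$. A set of edges $J\subseteq E(H)$ determines a vector $a(J)$ that counts its components by shape. The \emph{subgraph polynomial} is
\[
F(z)=\sum_{J\subseteq E(H)}z^{a(J)}\,.
\]
Equivalently, $F=\Xi(w)$, where $w_K$ is the variable for the shape of $K$. We work in the Banach algebra of power series with finite norm
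\[
\Big\|\sum_ab_az^a\Big\|=\sum_a|b_a|\,\rho^{|J_a|}\,,\qquad\rho=\frac1{64\Delta^2}\,.
\]
By Lemma~\ref{l:polymer}, the power series $1/F$ belongs to this algebra.

\begin{lemma}[truncated inverse]\label{l:inverse}
Let $Q$ be the polynomial formed by those terms of $1/F$ whose exponents $a$ satisfy
\begin{equation}\label{e:budgets}
v_i(a)\le10n_i\ \text{ for all }i\,,\qquad
a_\sigma\le10(N_\sigma+|\sigma|^2)\ \text{ for all ordinary }\sigma\,.
\end{equation}
Then $\|FQ-1\|\le0.01$.
\end{lemma}

\begin{proof}
Write the constraints \eqref{e:budgets} as $\ell_\beta(a)\le\tau_\beta$, where $\beta$ ranges over classes and ordinary shapes. For a set $\cB$ of constraints, let $Q_\cB$ consist of the terms of $1/F$ that violate every constraint in $\cB$. Since $Q_\varnothing=1/F$, inclusion--exclusion gives
\begin{equation}\label{e:incl.excl}
FQ-1=\sum_{\cB\ne\varnothing}(-1)^{|\cB|}FQ_\cB\,.
\end{equation}

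Fix $\cB$. Adjoin a variable $s_\beta$ for each $\beta\in\cB$, and extend the norm by giving each $s_\beta$ weight $2$. For a piece $K$ of shape $\sigma$, put
\[
w_K=z_\sigma\,,\qquad w_K'=z_\sigma\prod_{\beta\in\cB}s_\beta^{\ell_\beta(\sigma)}\,.
\]
The series $1/\Xi(w')$ is $1/F$ with each $z^a$ multiplied by $\prod_\beta s_\beta^{\ell_\beta(a)}$. So $FQ_\cB$ is obtained from $\Xi(w)/\Xi(w')$ by keeping the terms in which each $s_\beta$ has exponent greater than $\tau_\beta$, and then setting every $s_\beta=1$. Hence
\[
\|FQ_\cB\|\le\bigg\|\frac{\Xi(w)}{\Xi(w')}\bigg\|\prod_{\beta\in\cB}2^{-\tau_\beta}\,.
\]

We have $\sum_\beta\ell_\beta(\sigma)\le v(K)+1\le3|K|$. Thus $w_K$ and $w'_K$ have norm at most $(8\rho)^{|K|}=(8\Delta^2)^{-|K|}$, and Lemma~\ref{l:polymer} applies. Moreover $4^{|K|}\|w_K-w'_K\|\le2(2\Delta^2)^{-|K|}$, and the left-hand side is zero unless $\ell_\beta(\sigma)>0$ for some $\beta\in\cB$. If $\beta$ is the class $i$, then by (C1) the pieces meeting $X_i$ contribute at most $2n_i$ in total. If $\beta$ is the shape $\sigma$, the pieces of that shape contribute at most $N_\sigma$. In both cases the contribution is at most $\tau_\beta/5$. Since $(e^{1/5}/2)^{10}<2^{-7}$, we conclude that
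\[
\|FQ_\cB\|\le\prod_{\beta\in\cB}2^{-7\tau_\beta/10}\,.
\]
The $n_i$ are distinct, so together with (C3) we get
\[
\sum_\beta2^{-7\tau_\beta/10}\le\sum_{m\ge1}2^{-7m}+\sum_{m\ge1}2^{m^2}2^{-7(1+m^2)}<0.009\,.
\]
Now \eqref{e:incl.excl} gives $\|FQ-1\|\le e^{0.009}-1<0.01$.
\end{proof}

\subsection{Embedding by signed planting}\label{ss:signed}

Let $V_0,\dots,V_k$ be disjoint sets, and assign a positive probability to each color. A \emph{colored edge} is a pair of vertices of $\bigcup_iV_i$ together with a color. Let $\omega$ contain each colored edge $f$ independently, with the probability $q_f$ assigned to its color. A \emph{marked copy} of $H$ in $\omega$ is an injection $\phi$ with $\phi(X_i)\subseteq V_i$ that maps each edge of $H$ to an edge of $\omega$ of the same color. For a shape $\sigma$, let
\[
m_\sigma=\prod_in_i^{v_i(\sigma)}\prod_{f\in\sigma}q_f\,,\qquad
d_\sigma=\begin{cases}N_\sigma&\text{if $\sigma$ is ordinary,}\\
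\min\{n_i:i\ge1,\ v_i(\sigma)\ge1\}&\text{otherwise.}\end{cases}
\]

\begin{theorem}[signed planting]\label{t:signed}
Suppose that $|V_i|\ge12n_i$ for all $i$, and that
\begin{equation}\label{e:signed.condition}
m_\sigma\ge(44\Delta/\rho^2)^{|\sigma|}\,d_\sigma\qquad\text{for every shape }\sigma\,.
\end{equation}
Then $\omega$ contains a marked copy of $H$ with probability at least $0.99$.
\end{theorem}

\begin{proof}
Let $g(\omega)$ be the indicator that there is no marked copy. For a set $S$ of colored edges, put
\[
\chi_S(\omega)=\prod_{f\in S}\bigg(\frac{\mathbf 1\{f\in\omega\}}{q_f}-1\bigg)\,.
\]
These functions are orthogonal, and $\E\chi_S^2\le\prod_{f\in S}q_f^{-1}$. If $v_i(a)\le11n_i$ for all $i$, define
\[
\Lambda(z^a)=\E\big[g(\omega)\chi_{\phi(J_a)}(\omega)\big]\,,
\]
where $\phi$ is a uniformly random class-preserving injection of $J_a$, independent of $\omega$. Extend $\Lambda$ linearly. Note that $\Lambda(1)=\E g$.

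Let $z^a$ be a monomial of $Q$. Choose a uniformly random class-preserving injection $\phi$ of the disjoint union $H\sqcup J_a$; there is room for it by \eqref{e:budgets}. Its restriction to any subgraph is again uniform. Therefore
\[
\Lambda(Fz^a)=\E\bigg[g\,\chi_{\phi(J_a)}\sum_{J\subseteq E(H)}\chi_{\phi(J)}\bigg]
=\E\bigg[g\,\chi_{\phi(J_a)}\prod_{f\in\phi(H)}\frac{\mathbf 1\{f\in\omega\}}{q_f}\bigg]=0\,,
\]
because $g=0$ whenever $\phi(H)\subseteq\omega$. It follows that $\Lambda(FQ)=0$, that is,
\begin{equation}\label{e:identity}
\E g=-\Lambda(FQ-1)\,.
\end{equation}

Now let $z^a$ be a monomial of $FQ-1$. Then $v_i(a)\le11n_i$ for all $i$, and $a_\sigma\le11(N_\sigma+|\sigma|^2)$ for ordinary $\sigma$. Consequently $a_\sigma\le22^{|\sigma|}d_\sigma$ for every shape. The edge set $\phi(J_a)$ is uniformly distributed over its possible values. By (C2), the number of these values is at least
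\[
\prod_in_i^{v_i(a)}\Big/\prod_\sigma a_\sigma!\,(2\Delta)^{|\sigma|a_\sigma}\,.
\]
Using the Cauchy--Schwarz inequality, orthogonality, and then \eqref{e:signed.condition}, we obtain
\[
\Lambda(z^a)^2\le\E_\omega\Big[\big(\E_\phi\chi_{\phi(J_a)}\big)^2\Big]
\le\prod_{\sigma:\,a_\sigma\ge1}\bigg(\frac{a_\sigma(2\Delta)^{|\sigma|}}{m_\sigma}\bigg)^{a_\sigma}\le\rho^{2|J_a|}\,.
\]
Hence \eqref{e:identity} and Lemma~\ref{l:inverse} give $\E g\le\|FQ-1\|\le0.01$.
\end{proof}

With one class and one color, Theorem~\ref{t:signed} and Lemma~\ref{l:first}(a) already show that $G(12n,p)$ is likely to contain $H$ for some $p=O(\pE(H))$.

\subsection{An exchange inequality in a general Bernoulli model}\label{ss:exchange}

Let $\omega$ be a random subset of a finite set of \emph{items}, containing each item $f$ independently with probability $q_f$. Write $q(T)=\prod_{f\in T}q_f$. Let $\cS$ be a family of sets of items, called \emph{certificates}, and let $\cE$ be the event that $\omega$ contains a certificate. An item $f$ is \emph{pivotal} for $\omega$ if $\omega\cup\{f\}\in\cE$ and $\omega\setminus\{f\}\notin\cE$. Let $\Inf(f)$ be the probability of this. Russo's formula states that $\partial\P(\cE)/\partial q_f=\Inf(f)$.

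For sets of items $Y\subseteq T$, define the event
\[
\cP(T,Y)=\big\{\omega:\ \omega\cup T\in\cE,\text{ but }(\omega\cup T)\setminus\{f\}\notin\cE\text{ for each }f\in Y\big\}\,.
\]

\begin{lemma}[exchange]\label{l:exchange}
Let $R$ be a set of items. Consider finitely many triples $(T_\alpha,Y_\alpha,\nu_\alpha)$ with $\varnothing\ne Y_\alpha\subseteq T_\alpha\cap R$, $q(T_\alpha)>0$ and $\nu_\alpha\ge0$. Then
\[
\sum_\alpha\nu_\alpha\P\big(\cP(T_\alpha,Y_\alpha)\big)\le\kappa\sum_{f\in R}q_f\Inf(f)\,,
\qquad\text{where}\quad
\kappa=\max_{S\in\cS}\sum_{\alpha:\,Y_\alpha\subseteq S}\frac{\nu_\alpha}{q(T_\alpha\cap S)}\,.
\]
\end{lemma}

\begin{proof}
For each $\omega'\in\cE$, fix a certificate $S(\omega')\subseteq\omega'$. Let $\cE'$ be the set of $\omega'\in\cE$ that contain a pivotal item belonging to $R$. Then $\P(\cE')\le\sum_{f\in R}q_f\Inf(f)$.

Fix $(T,Y)=(T_\alpha,Y_\alpha)$ and $\omega\in\cP(T,Y)$. Choose a minimal $Z\subseteq T\setminus\omega$ such that $\omega'=\omega\cup Z\in\cE$. By minimality, $Z\subseteq S(\omega')$. Since $\omega'\subseteq\omega\cup T$, we have $\omega'\setminus\{f\}\notin\cE$ for every $f\in Y$. Thus $Y\subseteq S(\omega')$ and $\omega'\in\cE'$.

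The pair $(\omega',Z)$ determines $\omega$, and $\P(\omega)=\P(\omega')\prod_{f\in Z}(1-q_f)/q_f$. Summing over all $Z\subseteq T\cap S(\omega')$ gives
\[
\P\big(\cP(T,Y)\big)\le\sum_{\omega'\in\cE'}\P(\omega')\frac{\mathbf 1\{Y\subseteq S(\omega')\}}{q(T\cap S(\omega'))}\,.
\]
Multiply by $\nu_\alpha$ and sum over $\alpha$.
\end{proof}

\section{Characterization of the threshold for bounded-degree graphs}

We now prove Theorems~\ref{t:main} and~\ref{t:upper}.
\begin{itemize}
\item In \S\ref{ss:lower} we prove the lower bound of Theorem~\ref{t:main}.
\item In \S\ref{ss:special} we select the vertices of $H$ that will be sent to the pools.
\item In \S\ref{ss:pools} we embed $H$ with the help of the pools, and delete the largest pool.
\item In \S\ref{ss:delete} we delete the other pools. This proves Theorem~\ref{t:upper}, whose case $\eps=1/2$ is the upper bound of Theorem~\ref{t:main}.
\end{itemize}

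\subsection{Theorem~\ref{t:main} lower bound: coupon collecting}\label{ss:lower}

\begin{lemma}\label{l:coupon}
Let $1\le j\le n/2$, $\ell=\log(n/j)$ and $p\le1/2$. Let $\cK$ be a family of pieces with
\[
\sum_{K\in\cK}v(K)^2\mu_K(p)\le\frac\ell{200}\,.
\]
Then with probability at least $4/5-o(1)$, uniformly in $j$, $p$ and $\cK$, at least $j$ vertices of $G(n,p)$ lie in no copy of a member of $\cK$.
\end{lemma}

\begin{proof}
In this proof, a copy means a copy of a member of $\cK$. Fix a set $Y$ of $m=\lceil ne^{-\ell/2}\rceil$ vertices. For $y\in Y$, the expected number of copies containing $y$ and another vertex of $Y$ is at most $(m/n)\ell/200\le\ell e^{-\ell/2}/100$. So with probability at least $0.9$, at most $m\ell e^{-\ell/2}/10$ vertices of $Y$ lie in such copies.

Condition on the edges disjoint from $Y$. Let $Z$ be the conditional expected number of copies that meet $Y$ exactly in $y$; it is the same for all $y\in Y$. Since $\E Z\le\ell/200$, we have $Z\le\ell/20$ with probability at least $0.9$. Assume this holds. Each potential copy has an edge at $y$, so its conditional probability is at most $1/2$. By Harris's inequality, $y$ lies in no such copy with conditional probability at least $e^{-2Z}\ge e^{-\ell/10}$. These events are conditionally independent over $y\in Y$, and $me^{-\ell/10}\ge n^{2/5}$. With probability $1-o(1)$, at least $0.99me^{-\ell/10}$ of them occur.

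Altogether, with probability at least $4/5-o(1)$, the number of vertices in no copy is at least
\[
me^{-\ell/2}\big(0.99e^{2\ell/5}-\ell/10\big)\ge me^{-\ell/2}\ge j\,,
\]
where we used $\ell\ge\log2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}, lower bound]
We know that $p_c(H)\ge\pE(H)/2\ge n^{-2}$ and $\pcov(H)\le1$. So it suffices to show that $p_c(H)\ge\pcov(H)/(1000A)$ for large $n$.

Let $0<p<\pcov(H)$, and choose $j\le n/2$ for which \eqref{e:cov} fails. Put $\ell=\log(n/j)$, and let $\cK$ be the set of isomorphism classes of pieces of $H$ with $\mu_K(p)<\ell$. Fewer than $j$ vertices of $H$ lie in no copy of a member of $\cK$. The same then holds for any $n$-vertex graph containing $H$. On the other hand, for $p'=p/(1000A)$, tameness gives
\[
\sum_{K\in\cK}v(K)^2\mu_K(p')\le\ell\sum_{m\ge1}\frac{A^m4^m}{(1000A)^m}\le\frac\ell{200}\,.
\]
By Lemma~\ref{l:coupon}, $G(n,p')$ contains $H$ with probability less than $1/2$.
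\end{proof}

\subsection{Theorem~\ref{t:upper} first step: special vertices}\label{ss:special}

For the rest of the section, fix
\[
p=\max\{12\Delta\pE(H),\pcov^\eps(H)\}\,,
\]
so that \eqref{e:cov} and \eqref{e:emb} hold. Constants depend only on $\Delta$ and $\eps$. We may assume that $n$ is larger than any given constant and that $p$ is smaller than any given positive constant, since otherwise Theorem~\ref{t:upper} is trivial. All edge probabilities below are $O(p)$, so we may take them to be at most $1/2$.

Let $L\ge2^{4\Delta}$ be a constant, to be specified in \eqref{e:L}. \emph{None of the other constants introduced before \eqref{e:L} depends on $L$.} Put $p_1=Lp$. For $i\ge1$, define
\[
A_i=\{x\in V(H):\lambda_x(p)\ge i\}\,,\qquad
h_i=\min\Big\{(i+1)^2,\ \min_{x\in A_i}\lambda_x(p_1)\Big\}\,.
\]
Note that $h_i\ge2$, since $\lambda_x(p_1)\ge L\lambda_x(p)$.

\begin{lemma}\label{l:sum}
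We have $\sum_{i\ge1}1/h_i\le3$.
\end{lemma}

\begin{proof}
The indices with $h_i=(i+1)^2$ contribute at most $1$. For any other index, there are integers $m\ge1$ and $2\le v\le m+1$ with $h_i=L^mn^{v-1}p^m$ and $n^{v-1}p^m\ge i$. A given pair $(v,m)$ thus accounts for at most $n^{v-1}p^m$ indices, which together contribute at most $L^{-m}$. Finally, $\sum_{m\ge1}mL^{-m}\le2$.
\end{proof}

The edges at a pool vertex will be as sparse as the first moment allows. The next lemma chooses their densities. It also gives a small subgraph $W$ which witnesses that these densities are low. Let $E_x$ be the set of edges of $H$ at $x$. Given numbers $(\theta_f)_{f\in E_x}$, write $\theta(K)=\prod_{f\in K\cap E_x}\theta_f$.

\begin{lemma}[thinning]\label{l:thin}
Let $i\le\log n$, $x\in A_i$ and $h=h_i$. There are powers of two $\theta_f\in[h^{-2},1]$, for $f\in E_x$, and a connected subgraph $W\ni x$ of $H$ (possibly $x$ alone), such that:
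\begin{enumerate}[(a)]
\item $\theta(K)\mu_K(p_1)\ge1$ for every piece $K\ni x$ of $H$;
\item $\theta(W)\mu_W(p_1)\le2^\Delta$, and $\theta_f\le2h^{-2}$ for all $f\in E_x\setminus W$;
\item $L^{|W|/(2\Delta)}\le h$, and in particular $|W|\le\log_2(i+1)$;
\item $\mu_K(Lp_1)\ge hL^{|W|/(2\Delta)}$ for every piece $K\ni x$ of $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vectors $\theta\in[h^{-2},1]^{E_x}$ satisfying (a) form a compact set that contains the all-ones vector. Choose one that minimizes $\sum_f\theta_f$. Call a piece $K\ni x$ \emph{tight} if equality holds in (a). By minimality, every $f$ with $\theta_f>h^{-2}$ lies in a tight piece.

We claim that the union of two tight pieces $K,K'$ is tight. For any subgraph $J$, put $\pi(J)=\theta(J)n^{v(J)}p_1^{|J|}$. Then
\[
\pi(K\cup K')\,\pi(K\cap K')=\pi(K)\,\pi(K')=n^2\,.
\]
The function $\pi$ is multiplicative over components. The component of $x$ in $K\cap K'$ has $\pi\ge n$ by (a), and the other components have $\pi\ge1$ by \eqref{e:emb}. (A single vertex has $\pi=n$.) So $\pi(K\cup K')\le n$, and (a) forces equality.

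Let $W$ be the union of $x$ and all tight pieces. Then $\theta(W)\mu_W(p_1)=1$. Since $x\in A_i$, we have $\mu_W(p)\ge1$, and therefore
\[
L^{|W|}\le\mu_W(p_1)\le h^{2\Delta}\,.
\]
As $h\le(i+1)^2$ and $L\ge2^{4\Delta}$, this gives (c). Rounding each $\theta_f$ up to a power of two preserves (a) and gives (b).

For (d), note first that $\mu_K(p_1)\ge h$ by the definition of $h$. If $\mu_K(p_1)\ge h^2$, then (d) follows from (c). Otherwise, consider
\[
|K|\log\mu_W(p_1)-|W|\log\mu_K(p_1)\,.
\]
The terms in $\log p_1$ cancel, so this is an integer multiple of $\log n$. Its absolute value is at most $2\Delta|W|\log h=O((\log\log n)^2)$, so it is zero. Hence
\[
\frac{|W|}{|K|}=\frac{\log\mu_W(p_1)}{\log\mu_K(p_1)}\le2\Delta\,,
\]
and $\mu_K(Lp_1)\ge hL^{|K|}\ge hL^{|W|/(2\Delta)}$.
\end{proof}

For each $i\le\log n$ and $x\in A_i$, fix $\theta$ and $W$ as in Lemma~\ref{l:thin}. The \emph{pattern} of $x$ is the isomorphism class of the graph $W\cup E_x$, rooted at $x$, together with its subgraph $W$ and the numbers $\theta_f$. This graph has at most $s=1+\Delta+\log_2(i+1)$ vertices. So the number of patterns in $A_i$ is at most
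\[
3^{s^2}\big(1+4\log_2(i+1)\big)^\Delta\le D^i\,,
\]
for some $D=D(\Delta)\ge1$. Set
\[
c=\frac\eps{18eD\Delta^2}\,,\qquad n_i=\lceil c^in\rceil\,,\qquad k=\max\{i:c^in\ge1\}\,.
\]
Then $1\le k\le\log n$ and $n_{k+1}=1$. For $i\le k$ we have $n_i\le2c^in$, so $n=n_0>n_1>\dots>n_k$.

\begin{lemma}[special vertices]\label{l:special}
There are disjoint sets $X_i\subseteq A_i$ with $|X_i|=n_i$, for $1\le i\le k$, with the following properties. All vertices of $X_i$ have the same pattern. The balls of radius $i$ in $H$ around the vertices of $X_i$, taken over all $i$, are pairwise disjoint.
\end{lemma}

\begin{proof}
For $1\le i\le k$ we have $\eps e^{-i}n\ge c^in\ge1$. Applying \eqref{e:cov} with $j=\lfloor\eps e^{-i}n\rfloor$ gives $|A_i|\ge\eps e^{-i}n/2$. So some pattern is shared by at least $(9c\Delta^2)^in$ vertices of $A_i$. We choose $X_i$ greedily among these, for $i=k,k-1,\dots,1$. It suffices that each new vertex be at distance more than $2j$ from every vertex already placed in $X_j$, for all $j\ge i$. This excludes at most
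\[
\sum_{j=i}^k2\Delta^{2j}n_j\le8(c\Delta^2)^in
\]
vertices, so a choice is always available.
\end{proof}

Call the vertices of $X_1,\dots,X_k$ \emph{special}, and let $X_0$ consist of all other vertices. For a special vertex $x$, write $i(x)$ for its class and $H_x$ for its graph $W\cup E_x$. By Lemma~\ref{l:thin}(c), $H_x$ lies in the ball of radius $i(x)$ around $x$. Hence the graphs $H_x$ are vertex-disjoint.

If a piece $K$ contains two or more special vertices, then it contains a path from each of them to the outside of the corresponding ball. In that case
\begin{equation}\label{e:spacing}
\sum_{x\in V(K)\text{ special}}i(x)\le|K|\,.
\end{equation}

We now color the edges of $H$. For each $x\in X_i$, fix an isomorphism from the common pattern of $X_i$ to $H_x$. If $f$ is an edge at the root of the pattern, give its image the color $(i,f)$, and give this color the \emph{weight} $\theta_f$. All edges inside $X_0$ receive color $0$, which has weight $1$. This defines a marking of $H$.

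\subsection{Theorem~\ref{t:upper} second step: embedding with pools}\label{ss:pools}

Let $V=[n]$. Let $U_0,\dots,U_k$ be further disjoint sets, the \emph{pools}, with $|U_i|=48n_i$. Consider the Bernoulli model with the following items:
\begin{itemize}
\item each vertex of $U_i$, present with probability $t_i\le1/2$;
\item each colored edge on $V\cup U_0\cup\dots\cup U_k$, present with probability $q$ times the weight of its color.
\end{itemize}
Take any injection $\phi$ with $\phi(X_0)\subseteq V\cup U_0$ and $\phi(X_i)\subseteq U_i$ for $i\ge1$. Its certificate consists of the pool vertices in its image and the colored edges $\phi(H)$. Let $\cE_0$ be the event that $\omega$ contains such a certificate.

\begin{lemma}\label{l:start}
Let $B_0=44\Delta\cdot2^{4\Delta}/(c\rho^2)$. If $q=B_0p_1$ and all $t_i=1/2$, then $\P(\cE_0)\ge0.9$.
\end{lemma}

\begin{proof}
By Hoeffding's inequality, every $U_i$ has at least $12n_i$ vertices present, except with probability at most $\sum_ie^{-6n_i}<0.01$. Condition on such an outcome, and let $V_i$ be the set of present vertices of $U_i$. By Theorem~\ref{t:signed}, it remains to check \eqref{e:signed.condition}.

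For an ordinary shape, \eqref{e:emb} gives $m_\sigma\ge B_0^{|\sigma|}N_\sigma$. Otherwise, take a piece $K$ of shape $\sigma$ and a special vertex $x\in K$ with $n_{i(x)}=d_\sigma$. The weights of the edges of $K$ at any other special vertex, say of class $j$, have product at least $h_j^{-2\Delta}\ge2^{-4\Delta j}$. Also $n_j/n\ge c^j$. By Lemma~\ref{l:thin}(a) at $x$, and by \eqref{e:spacing},
\[
m_\sigma\ge n_{i(x)}\,\theta(K)\mu_K(q)\prod_{x'\ne x}(c\,2^{-4\Delta})^{i(x')}
\ge d_\sigma\,(B_0c\,2^{-4\Delta})^{|\sigma|}\,,
\]
where $x'$ ranges over the other special vertices of $K$. This is \eqref{e:signed.condition}.
\end{proof}

We will use the following observation twice. It holds for any family of certificates in which a certificate containing an edge at a pool vertex also contains that vertex. Let $u$ be a pool vertex and $Z$ a set of edges. Let $\omega^{u,Z}$ be $\omega$ with $u$, all edges at $u$, and all of $Z$ removed. Then for sets of edges $Y\subseteq T$,
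\begin{equation}\label{e:forget}
\P\big(\omega^{u,Z}\in\cP(T,Y)\big)\le2^{|Z|+1}\,\P\big(\cP(T,Y)\big)\,.
\end{equation}
Indeed, the event that $u$ and all of $Z$ are absent has probability at least $2^{-|Z|-1}$ and is independent of $\omega^{u,Z}$. On this event the edges at $u$ are irrelevant, so $\omega\in\cP(T,Y)$ if and only if $\omega^{u,Z}\in\cP(T,Y)$.

\begin{lemma}[deleting $U_0$]\label{l:U0}
There is a constant $B\ge1$, independent of $L$, such that $\P(\cE_0)\ge0.9$ when $q=Bp_1$, $t_0=0$ and $t_1=\dots=t_k=1/2$.
\end{lemma}

\begin{proof}
Suppose $u\in U_0$ is pivotal for $\omega$, and write $\omega^u=\omega^{u,\varnothing}$. Then $\omega^u\notin\cE_0$. Take an injection $\phi$ whose certificate lies in $\omega\cup\{u\}$. Necessarily $\phi(x)=u$ for some $x\in X_0$. Since $H$ has $n$ vertices and $X_1$ is mapped outside $V$, at least $n_1$ vertices $y\in V$ are not in the image of $\phi$.

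For each such $y$, we may send $x$ to $y$ instead of $u$. Adding the required edges at $y$ to $\omega^u$ produces a member of $\cE_0$. Let $Y$ be a minimal subset of these edges with $\omega^u\cup Y\in\cE_0$. Then $Y\ne\varnothing$ and $\omega^u\in\cP(Y,Y)$. Moreover, $\omega$ contains the edges obtained from $Y$ by replacing $y$ with $u$. For fixed $y$ and $Y$, this last event has probability $q(Y)$ and is independent of $\omega^u$. By \eqref{e:forget},
\[
n_1\Inf(u)\le2\sum_{y\in V}\sum_Yq(Y)\,\P\big(\cP(Y,Y)\big)\,,
\]
where $Y$ ranges over nonempty sets of colored edges at $y$.

Apply Lemma~\ref{l:exchange} to the inner sum, with $R$ the set of edges at $y$. A certificate has at most $\Delta$ edges at $y$, so $\kappa\le2^\Delta$. Each edge has two endpoints, so Russo's formula gives
\[
\frac{\partial\P(\cE_0)}{\partial t_0}\le\frac{2^{\Delta+2}|U_0|}{n_1}\sum_{\text{edges }f}q_f\Inf(f)
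\le C_0\,q\frac{\partial\P(\cE_0)}{\partial q}\,,\qquad C_0=\frac{48\cdot2^{\Delta+2}}c\,.
\]
Hence $\P(\cE_0)$ is nondecreasing along the path $t_0=1/2-s$, $q=B_0p_1e^{C_0s}$, for $0\le s\le1/2$. By Lemma~\ref{l:start} we may take $B=B_0e^{C_0/2}$.
\end{proof}

\subsection{Theorem~\ref{t:upper} last step: deleting the small pools}\label{ss:delete}

The argument of Lemma~\ref{l:U0} would lose a constant factor for each of the $k\asymp\log n$ remaining pools. We use the witnesses $W$ to do better. From now on $q=Bp_1$ and $t_0=0$, and we fix
\begin{equation}\label{e:L}
L=(4\Delta B)^{2\Delta}\,.
\end{equation}
We add one more item for each pair of vertices of $V$: a \emph{plain} edge, present with probability $r\ge Lp_1$. Note that $r\ge q$.

For $1\le i\le k$, consider the injections $\phi$ with
\[
\phi(X_j)\subseteq V\ \text{ for }j<i\,,\qquad\phi(X_i)\subseteq V\cup U_i\,,\qquad\phi(X_j)\subseteq U_j\ \text{ for }j>i\,.
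\]
A certificate for $\phi$ consists of:
\begin{itemize}
\item for each $x$ with $\phi(x)\notin V$, the vertex $\phi(x)$ and the edges $\phi(H_x)$ in their own colors;
\item for each remaining edge of $H$, its image, either as a plain edge or as an edge of color $0$.
\end{itemize}
Edges of the second kind have both endpoints in $V$. Let $\cE_i$ be the event that $\omega$ contains such a certificate. Note that a plain edge in a certificate can always be replaced by the edge of color $0$ on the same pair.

\begin{lemma}[cost of deleting $U_i$]\label{l:Ui}
There is a constant $C_1$ such that, for all $1\le i\le k$, $t_i\le1/2$ and $Lp_1\le r\le1/2$,
\[
\frac{\partial\P(\cE_i)}{\partial t_i}\le\frac{C_1}{h_i}\,r\frac{\partial\P(\cE_i)}{\partial r}\,.
\]
\end{lemma}

\begin{proof}
Write $h=h_i$. Let the common pattern of $X_i$ have root $o$, witness $W$, root edges $E_o$ and weights $\theta$. Let $W^\circ$ be the set of edges of $W$ not incident to $o$. For $y\in V$, a \emph{datum at $y$} is a pair $(Y,\psi)$, where $\varnothing\ne Y\subseteq E_o$ and $\psi$ is an injection of $V(W\cup Y)$ into $V$ with $\psi(o)=y$. Images of edges under $\psi$ are understood to be plain edges. To each datum we attach
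\[
T(Y,\psi)=\psi(W^\circ\cup Y)\,,\qquad\nu(Y,\psi)=2^{|W|+1}\,\theta(W\cup Y)\,q^{|W\cup Y|}\,.
\]

\emph{Moving a pivotal vertex.} We first show that, for each $u\in U_i$,
\begin{equation}\label{e:move}
n_{i+1}\Inf(u)\le\sum_{y\in V}\ \sum_{(Y,\psi)\text{ at }y}\nu(Y,\psi)\,\P\Big(\cP\big(T(Y,\psi),\psi(Y)\big)\Big)\,.
\end{equation}
Suppose $u$ is pivotal for $\omega$. Take $\phi$ with a certificate in $\omega\cup\{u\}$. Then $\phi(x)=u$ for some $x\in X_i$; we identify $H_x$ with the pattern. The number of vertices of $V$ outside the image of $\phi$ equals the number of vertices of $H$ mapped to pools. This is at least $n_{i+1}$, also when $i=k$, since $n_{k+1}=1$.

Let $y\in V$ be outside the image, and let $\psi$ be $\phi$ modified to send $x$ to $y$. Let $Z$ be the set of edges $\phi(W^\circ)$ in color $0$, so that $Z\subseteq\omega$. We have
\[
\omega^{u,Z}\cup\psi(W^\circ\cup E_o)\in\cE_i\,,\qquad\omega^{u,Z}\cup\psi(W^\circ)\notin\cE_i\,.
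\]
The first relation is witnessed by $\psi$: the edges of $H_x$ may now be plain, because $H_x$ is disjoint from every other $H_{x'}$. For the second, suppose there were a certificate. Replacing its edges in $\psi(W^\circ)$ by those of $Z$ would give a certificate in $\omega\setminus\{u\}$, contrary to pivotality.

Choose a minimal $Y\subseteq E_o$ with $\omega^{u,Z}\cup\psi(W^\circ\cup Y)\in\cE_i$. Then $Y\ne\varnothing$, and restricting $\psi$ gives a datum at $y$ with two properties:
\begin{enumerate}[(i)]
\item $\omega$ contains the colored copy of $W\cup Y$ given by $\psi$, with $y$ replaced by $u$;
\item $\omega^{u,Z}\in\cP(T(Y,\psi),\psi(Y))$.
\end{enumerate}
The set $Z$ is determined by the datum. For a fixed datum, (i) has probability $\theta(W\cup Y)q^{|W\cup Y|}$. It involves only edges at $u$ and edges of $Z$, so it is independent of (ii). Now \eqref{e:move} follows from \eqref{e:forget}.

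\emph{Bounding the exchange constant.} Fix $y$, and apply Lemma~\ref{l:exchange} to the inner sum of \eqref{e:move}, with $R$ the set of plain edges at $y$. We claim that
\begin{equation}\label{e:kappa}
\kappa\le4(4\Delta)^\Delta/h\,.
\end{equation}
Fix a certificate $S$. Its plain edges form a copy of a subgraph of $H$. Sort the data with $\psi(Y)\subseteq S$ according to $Y$ and to the set $I$ of edges of $W$ that $\psi$ maps into $S$. There are at most $2^{\Delta+|W|}$ pairs $(Y,I)$. Each satisfies $Y\cap W\subseteq I$ and
\[
|T(Y,\psi)\cap S|\le|I|+|Y\setminus W|\,.
\]

Regard $I$ as a spanning subgraph of $W$, and let $I_0$ be the component of $o$. By (C2), there are at most $\Delta^{|W|}$ choices for $\psi$ on $I_0$. On any other component $K$ there are at most $n^{v(K)}r^{|K|}$ choices; this follows from \eqref{e:emb}, and is trivial for a single vertex. The remaining endpoints of $Y$ go to neighbors of $y$ in $S$, in at most $\Delta^\Delta$ ways. So the number of $\psi$ is at most
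\[
\Delta^{\Delta+|W|}\,n^{v(W)-v(I_0)}\,r^{|I|-|I_0|}\,.
\]
Using $q\le r$, and then Lemma~\ref{l:thin}(b) with $q=Bp_1$, the pair $(Y,I)$ contributes to $\kappa$ at most
\[
2\Delta^\Delta(2\Delta)^{|W|}\,\theta(W)\mu_W(q)\,\frac{\theta(Y\setminus W)}{\mu_{I_0}(r)}
\le2(2\Delta)^\Delta(2\Delta B)^{|W|}\,\frac{\theta(Y\setminus W)}{\mu_{I_0}(r)}\,.
\]

The last fraction is at most $2/(hL^{|W|/(2\Delta)})$. If $I_0$ has an edge, this follows from Lemma~\ref{l:thin}(d). If $I_0$ is the single vertex $o$, then $\mu_{I_0}(r)=1$ and $Y\cap W=\varnothing$. In this case $\theta(Y\setminus W)\le2h^{-2}$ by Lemma~\ref{l:thin}(b), and we apply Lemma~\ref{l:thin}(c). By \eqref{e:L} we have $L^{|W|/(2\Delta)}=(4\Delta B)^{|W|}$. Summing over $(Y,I)$ proves \eqref{e:kappa}.

Each plain edge has two endpoints, so \eqref{e:move} and \eqref{e:kappa} give
\[
n_{i+1}\Inf(u)\le\frac{8(4\Delta)^\Delta}h\,r\frac{\partial\P(\cE_i)}{\partial r}\,.
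\]
The lemma follows by summing over $u\in U_i$, since $|U_i|/n_{i+1}\le96/c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
Start with $r=Lp_1$ and $t_1=\dots=t_k=1/2$. Since $t_0=0$, the event $\cE_0$ almost surely implies $\cE_1$. By Lemma~\ref{l:U0}, $\P(\cE_1)\ge0.9$.

For $i=1,\dots,k$ in turn, lower $t_i$ from $1/2$ to $0$ at unit speed, while raising $\log r$ at speed $C_1/h_i$. By Lemma~\ref{l:Ui}, $\P(\cE_i)$ does not decrease. Once $t_i=0$, the event $\cE_i$ almost surely implies $\cE_{i+1}$ for $i<k$, and we continue. By Lemma~\ref{l:sum}, throughout the process
\[
r\le L^2e^{3C_1/2}\,p\,.
\]
At the end no pool vertex is present and $\P(\cE_k)\ge0.9$. On this event, the plain edges and the edges of color $0$ inside $V$ together contain a copy of $H$. Their union is an Erd\H{o}s--R\'enyi graph on $n$ vertices with density at most $q+r=O(p)$. Hence $p_c(H)=O(p)$.
\end{proof}

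\section{Conclusion}

For bounded-degree graphs, the threshold can exceed the order of the expectation threshold only when $H$ is nearly spanning and has too few vertices with easy surroundings. For tame graphs, the covering threshold measures the excess up to a constant.

One case remains undecided. A nearly spanning graph may have superexponentially many types of small pieces. A poor vertex of $G(n,p)$ can then choose among many roles, each of which is unlikely on its own, and $\pcov$ may overestimate the obstruction. Theorem~\ref{t:upper} and Lemma~\ref{l:coupon} both still apply, but we have not shown that they match. This leads to the question:
\begin{quotation}
\centering\emph{For every bounded-degree graph, are the first moment and\\ Lemma~\ref{l:coupon} the only obstructions, up to a constant?}
\end{quotation}
It would also be interesting to find the right statement for growing degrees. There the examples of \cite{Dub26} show that coupon collecting can take place over objects other than vertices.

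\end{document}
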